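\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\git}{/\!\!/}
\newcommand{\uu}{\check{\mathfrak{u}}}
\newcommand{\jj}{\mathfrak{j}}

\begin{document}

\title[Rankin--Selberg integrals and null cones]{Rankin--Selberg integrals and null cones: the numerology of Ginzburg and Rallis}
\author{Claude}
\date{Autonomous unpublished manuscript}

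\begin{abstract}
Ginzburg and Rallis observed that, when a Rankin--Selberg integral represents the $L$-function of a representation $V$ of the dual group, the invariants of $V$ form a polynomial ring whose generators are tied to the Eisenstein series. Two instances of this underlie the singular examples of relative Langlands duality found by Chen and Venkatesh.

We prove a general form of this numerology. The normalizing factor of the Eisenstein series always bounds the invariants of $V$. It determines their Hilbert series when the integral unfolds to the Whittaker model and takes no Fourier coefficient of the Eisenstein series. As a consequence many $L$-functions, such as the triple product on $\GL_3$, have no Rankin--Selberg integral built from one degenerate Eisenstein series on a split group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Ginzburg--Rallis numerology}
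Let $G$ be a split semisimple group over a number field, and $V$ a representation of its dual group $\check G$. A Rankin--Selberg integral for $V$ is an identity, up to finitely many Euler factors, of the form
\begin{equation}\label{global}
\int_{[H]}\varphi(h)\,\theta(h)\,E(h,s)\,dh\ \sim\ \frac{L(\frac12+\frac s\kappa,\varphi,V)}{\mbox{normalizing factor of $E$}}.
\end{equation}
Here $\varphi$ is a cusp form on $G$ and $E$ is an Eisenstein series for a maximal parabolic subgroup $P$ of a second group $J$. The group $H$ maps to both $G$ and $J$, and $\theta$ is an auxiliary function, such as an additive character or a theta series. The normalizing factor is a product of zeta functions read off from the constant term of $E$.

Such identities have been found one at a time. Ginzburg and Rallis \cite{GR} noticed regularities among them, which Ginzburg and Hundley \cite[\S1]{GH1} summarize as follows.
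\begin{itemize}
\item[(a)] The ring $\C[V]^{\check G}$ is always a polynomial ring.
\item[(b)] Representations whose invariants have the same degrees often use the same Eisenstein series.
\item[(c)] The number of generators is at most the number $r$ of irreducible pieces in the nilradical of the parabolic (taken on the dual side).
\end{itemize}
They stress that these rules are empirical and that they know no theoretical reason for them. Chen and Venkatesh \cite{CV} recast the integrals of Garrett \cite{Garrett} and Ginzburg \cite{Ginzburg} as dualities in which the spectral side is the \emph{null cone} of $V$, and suggested that this should lead towards an explanation.

Our main results, Theorems \ref{thmA} and \ref{thmB}, give one. They apply to integrals that represent $V$ in the sense of Definition \ref{represents}, which is the local form of \eqref{global}. Write the normalizing factor in terms of $s'=\frac12+\frac s\kappa$, and let $D$ be the multiset of integers $d$ for which $\zeta(ds')$ is one of its factors.

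\begin{itemize}
\item \emph{The Eisenstein series bounds the invariants.} For every $\ell\ge1$, the locus in $V\git\check G$ fixed by the $\ell$th roots of unity has dimension at most $\#\{d\in D:\ell\mid d\}$.

\item \emph{There are few possibilities for $D$.} Suppose $E$ is degenerate, that is, induced from a character. Then $D$ has at most one element, or is one of
\begin{equation}\label{lists}
(2,3),\ \ (2,4),\ \ (3,6),\ \ (2,3,4),\ \ (2,4,6),\ \ (2,3,4,5),\ \ (2,3,4,5,6).
\end{equation}
This proves (c). It proves (a) except for four parabolic subgroups of $F_4,E_7,E_8$. For those four we prove (a) when $\check G$ is simple and $V$ is irreducible, with one possible exception.

\item \emph{Often the bound is an equality.} Suppose that the integral unfolds to the Whittaker model and takes no Fourier coefficient of $E$. Then the Hilbert series of $\C[V]^{\check G}$ is $\prod_{d\in D}(1-t^d)^{-1}$. This explains (b), and it explains why null cones appear in \cite{CV}. The remaining zeta functions in the normalizing factor also acquire a meaning: they come from the invariants of $V\oplus V^*$.

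\item \emph{The method has limits.} No integral with a degenerate Eisenstein series represents the triple product $L$-function of $\GL_n$ for $n\ge3$, the quadruple product or the symmetric fifth power for $\GL_2$, or the adjoint $L$-function of $\GL_n$ for $n\ge7$. See Corollary \ref{nogo}.
\end{itemize}

We take the identity \eqref{global} as a hypothesis and do not prove that any particular integral satisfies it. We treat a single Eisenstein series on a split linear group. Thus covering groups, and integrals in which $s$ enters through a second factor, lie outside our results.

\subsection{Parseval's identity: motivation}
The local identity behind the classical integral of Rankin and Selberg is
$$\sum_{k\ge0}\mathrm{tr}(S^kA)\,\mathrm{tr}(S^kB)\,t^k=\frac{1-t^2}{\det(1-tA\otimes B)}.$$
Take the mean square of both sides over $A,B\in\mathrm{SU}(2)$. On the left we get $(1-t\bar t)^{-1}$. On the right, Molien's formula gives $|1-t^2|^2$ times the bigraded Hilbert series of the invariants of $V\oplus V^*$, where $V=\C^2\otimes\C^2$. That Hilbert series is therefore
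$$\frac1{(1-t^2)(1-t\bar t)(1-\bar t^2)}.$$
Setting $\bar t=0$ shows that $V$ has one invariant, of degree $2$.

For this last conclusion we only needed that the mean square on the left depends on $|t|$ alone. That is a general fact. Unfolding is an isometry, and the length of the spherical section does not vary along the unitary axis.

When a Fourier coefficient of $E$ is taken, this length is no longer constant. What survives is that each coefficient in the character expansion of the local integral is an entire function of $s$. The normalizing factor must then cancel the poles of the Hilbert series of every module of covariants of $V$.

\subsection{Connection to earlier work}
The description of Rankin--Selberg integrals by cones over flag varieties is due to Sakellaridis \cite{S1}. The fact that unfolding is a unitary operation is due to Sakellaridis and Venkatesh \cite[\S9.5]{SV}. Sakellaridis \cite{S2} used the Plancherel formula to relate $L$-factors to volumes of homogeneous spherical varieties, and our use of Parseval's identity is in the same spirit.

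Null cones lie outside the smooth theory of \cite{BZSV}. After \cite{CV}, a further singular duality was found in \cite{CCGT}, and Chen \cite{Chen} classified the spherical null cones as candidates for more. Both papers treat the numerology as an observation about examples.

Lemma \ref{stable} is proved for the Whittaker character in \cite{LM}, and our proof adapts the change of variables that underlies \cite{MW}. Comparing pole orders at roots of unity, as in Lemma \ref{fixed}, is a device of Springer \cite{Springer}. We use the invariant theory of \cite{Kempf, KPV, Popov}, recalled in \S\ref{invfacts}.

\subsection{Notation}
\subsubsection{Groups}
$G$ is split semisimple, with maximal unipotent subgroup $U$. The group $J$ is split, simple and adjoint, and $P\subset J$ is a maximal parabolic subgroup with Levi factor $M$. Integrals written on similitude groups are brought to this form by dividing by centers. We write $\omega$ for the fundamental weight attached to $P$, and $n$ for its order modulo the root lattice. Thus $n\omega$ generates the characters of $P$.

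\subsubsection{Local notation}
All groups and maps are defined over a number field, and we discard finitely many places whenever convenient. At a remaining place, $F,\OO,\varpi,q$ are the local field, its integers, a uniformizer and the size of the residue field. The character $\psi$ of $F$ has conductor $\OO$. Haar measures give volume one to integral points, and inductions are unitary.

\subsubsection{Representations}
For a dominant weight $\lambda$ of $\check G$, let $\chi_\lambda$ be the irreducible character and $T_\lambda$ the Hecke operator with Satake transform $\chi_\lambda$. We assume $V\neq0$, and write $\C[V]$ for its symmetric algebra. None of our conclusions distinguishes $V$ from its dual. The $m$-dimensional irreducible representation of $\SL_2$ is $[m]$.

\section{Automorphic periods}

\subsection{The normalizing factor}\label{normalizing}
Fix a homomorphism $\xi:\SL_2\to\check M$. Let $\sigma$ be the unramified representation of $M(F)$ with Satake parameter $\xi(\mathrm{diag}(q^{1/2},q^{-1/2}))$, which we take to be unitary. Put
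$$I(s)=\mathrm{Ind}_{P(F)}^{J(F)}(\sigma\otimes|\omega|^s),\qquad z=q^{-s/n},$$
and let $f^0\in I(s)$ be the standard spherical section. The representation $I(s)$ depends on $s$ only through $z$.

Two cases matter most. In the \emph{degenerate} case $\xi$ is principal and $\sigma$ is trivial. In the \emph{generic} case $\xi$ is trivial. The generic case arises from an Eisenstein series induced from a generic cusp form $\tau$. Its unramified computation is an identity in the Satake parameter of $\tau$, and we specialize that parameter to $1$.

The nilradical of the dual parabolic is graded by $\omega$, say $\uu=\uu_1\oplus\dots\oplus\uu_r$. Decompose it under $\xi$, and record each summand $[m]\subset\uu_i$ as a pair $(i,m)$. The Gindikin--Karpelevich formula for $f^0$ telescopes to
$$\prod_{(i,m)}\frac{\zeta_F(is-\frac{m-1}2)}{\zeta_F(is+\frac{m+1}2)}.$$
The denominator is the local normalizing factor. We denote its inverse by
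\begin{equation}\label{delta}
\delta(s)=\prod_{(i,m)}\bigl(1-q^{-is-(m+1)/2}\bigr).
\end{equation}

\subsection{Fourier coefficients}
Choose an $\mathfrak{sl}_2$-triple in the Lie algebra $\jj$ of $J$, possibly zero. Let $\eta$ be its cocharacter and $\jj=\bigoplus\jj_i$ the resulting grading. Let $e\in\jj^*$ be the Killing pairing with the lowering element, so that $e$ vanishes on $\jj_i$ for $i\ne2$. The maps
\begin{equation}\label{inj}
\jj_i\longrightarrow\jj_{2-i}^*,\qquad x\longmapsto\langle e,[x,\cdot\,]\rangle\qquad(i\ge1)
\end{equation}
are injective. At almost all places they remain injective modulo $\varpi$.

A \emph{Fourier subgroup} is a group $N=\exp\mathfrak n$ with $\mathfrak n=\mathfrak l\oplus\jj_{\ge2}$, where $\mathfrak l\subset\jj_1$ is isotropic for $\langle e,[\cdot,\cdot]\rangle$. It carries the character $\psi_N(\exp x)=\psi(\langle e,x\rangle)$. With $\alpha=\eta(\varpi)$, the compact groups $N_j=\alpha^{-j}N(\OO)\alpha^j$ increase and exhaust $N(F)$.

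\begin{lem}\label{stable}
Let $K'\subset J(F)$ be a compact open subgroup. There is a $j_0$, depending only on $K'$, such that for every bi-$K'$-invariant function $f$ on $J(F)$ the integral $\int_{N_j}f\psi_N$ is independent of $j\ge j_0$.
\end{lem}

We call this common value the \emph{stable integral} over $N(F)$.

\begin{proof}
We may assume $N\ne1$. Let $K_k\subset J(\OO)$ denote the principal congruence subgroups. Let $c$ be the top degree of the grading, so that $N\cap K_c\subset\alpha N(\OO)\alpha^{-1}$. Put
$$f_j(g)=f(\alpha^{-j}g\alpha^j),\qquad\psi_j(\exp x)=\psi(\varpi^{-2j}\langle e,x\rangle).$$
It suffices to show, for large $j$, that $\int_Cf_j\psi_j=0$ for every nontrivial coset $C=v_0(N\cap K_c)$ in $N(\OO)$. Indeed, after conjugation by $\alpha^j$, the set $N_j-N_{j-1}$ is a union of such cosets.

Let $\mathfrak w\subset\jj_{\le1}$ be a graded complement to $\mathfrak n$ over $\OO$, and put $k=2j-c$. Two facts hold for large $j$.
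\begin{itemize}
\item[(i)] The function $f_j$ is bi-invariant under $\exp y$ for $y\in\varpi^k\jj_{\le1}(\OO)$. This is because $\Ad(\alpha^{-j})y\in\varpi^{j-c}\jj(\OO)$.
\item[(ii)] The map $(x,w)\mapsto\log(\exp x\exp w)$ is an isometry from $\varpi^k\mathfrak n(\OO)\times\varpi^k\mathfrak w(\OO)$ onto $\varpi^k\jj(\OO)$, congruent to $x+w$ modulo $\varpi^{2k}$. This follows from the Campbell--Hausdorff formula.
\end{itemize}
Fix $y\in\varpi^k\jj_{\le1}(\OO)$. For $v\in C$, use (ii) to write $v^{-1}\exp(y)v=\exp x\exp w$, and set
$$\tau(v)=v\exp x=\exp(y)\,v\exp(-w).$$
The element $x$ depends on $v$ with Lipschitz constant at most $q^{-k}$. So $\tau$ is an isometry of $C$ into itself for the congruence metric. It is therefore bijective and preserves Haar measure.

By (i) we have $f_j(\tau v)=f_j(v)$. By (ii), and because $e$ vanishes on $\mathfrak w$ and $2k\ge2j$,
$$\psi_j(\tau v)=\psi_j(v)\,\psi\bigl(\varpi^{-2j}\langle e,\Ad(v^{-1})y\rangle\bigr).$$
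The last factor is constant on $C$, since $\varpi^{-2j}y\in\varpi^{-c}\jj(\OO)$. Hence the integral over $C$ vanishes unless
\begin{equation}\label{crit}
\langle e,\Ad(v_0^{-1})y\rangle\equiv0\pmod{\varpi^c}\quad\mbox{for all }y\in\jj_{\le1}(\OO).
\end{equation}
Write $v_0=\exp(\sum x_i)$ with $x_i\in\jj_i$, and take $i$ minimal with $x_i\not\equiv0$ modulo $\varpi^c$. For $y\in\jj_{2-i}(\OO)$, the left side of \eqref{crit} is congruent to $-\langle e,[x_i,y]\rangle$. Since \eqref{inj} is injective modulo $\varpi$, the condition \eqref{crit} fails.
\end{proof}

\subsection{The local period}\label{localperiod}
The local data of \eqref{global} are the following.
\begin{itemize}
\item A unimodular linear algebraic group $H$, with homomorphisms to $G$ and $J$.
\item A smooth unitary representation $\Theta$ of $H(F)$, with an $H(\OO)$-fixed unit vector $\theta^0$.
\item A normal subgroup $N\subset H$, possibly trivial. It maps trivially to $G$, maps isomorphically onto a Fourier subgroup of $J$, and acts on $\Theta$ by $\psi_N^{-1}$.
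\end{itemize}
Let $H(F)$ act on $C_c^\infty(G(F))$ by left translation. We require the matrix coefficients of $C_c^\infty(G(F))\otimes\Theta$ to have compact support modulo $N(F)$. This holds whenever $H/N\to G$ has finite kernel. It also holds for Fourier--Jacobi coefficients, because matrix coefficients of a Heisenberg group with nontrivial central character have compact support modulo the center. Fourier coefficients of the cusp form need no separate treatment, since $H$ need not be reductive.

Let $\mathcal T$ be the space of families in $C_c^\infty(G(F))\otimes\Theta\otimes I(s)$ that are $\C[z^{\pm1}]$-linear combinations of flat sections. Hecke operators act on it by right convolution in the first factor. The \emph{basic vector} is
$$\Phi=1_{G(\OO)}\otimes\theta^0\otimes f^0.$$
For $\Phi_1,\Phi_2\in\mathcal T$ and imaginary $s$, put
\begin{equation}\label{pairing}
\langle\Phi_1,\Phi_2\rangle_H=\int_{N(F)\backslash H(F)}\int_{N(F)}^{\mathrm{st}}\langle\Phi_1,vh\,\Phi_2\rangle\,dv\,dh.
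\end{equation}

\begin{prop}\label{laurent}
The function $\langle\Phi_1,\Phi_2\rangle_H$ is a Laurent polynomial in $z$.
\end{prop}

\begin{proof}
We may take pure tensors, with components $f_1,f_2$ in $I(s)$. The outer integral is over a compact set independent of $s$. For $h$ in a compact lift of that set, the functions $g\mapsto\langle f_1,ghf_2\rangle$ are bi-invariant under one compact open subgroup, again independent of $s$. By Lemma \ref{stable}, the inner integral may be taken over a fixed $N_j$. So \eqref{pairing} is a finite linear combination of values $\langle f_1,gf_2\rangle$, with constant coefficients. Each such value is a Laurent polynomial in $z$, as one sees in the compact model of $I(s)$.
\end{proof}

\section{Spectral periods}

\subsection{Covariants and null cones}
Expand the local $L$-factor of $V$ in characters:
\begin{equation}\label{expand}
\det(1-tx\,|\,V)^{-1}=\sum_\lambda p_\lambda(t)\,\chi_\lambda(x).
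\end{equation}
Then $p_0$ is the Hilbert series of $R=\C[V]^{\check G}$. Each $p_\lambda$ is the Hilbert series of a finitely generated $R$-module, so it is a rational function with poles only at roots of unity. The bigraded Hilbert series of $\C[V\oplus V^*]^{\check G}$ is
\begin{equation}\label{bigraded}
\mathcal H(t,u)=\sum_\lambda p_\lambda(t)\,p_\lambda(u).
\end{equation}
It is rational, it converges for $|t|,|u|<1$, and $\mathcal H(t,0)=p_0(t)$.

Put $Q=V\git\check G=\mathrm{Spec}\,R$, with its scaling action of $\Gm$. The null cone $\mathcal N\subset V$ is the fiber over $0\in Q$. We call $V$ \emph{cofree} if $R$ is a polynomial ring and $\C[V]$ is free over it. If $V$ is cofree, with generators of degrees $e_1,\dots,e_k$, then the nonlinear $L$-factor of $\mathcal N$ in the sense of \cite{CV} is
\begin{equation}\label{nonlinear}
\mathrm{tr}\bigl(tx\,|\,\C[\mathcal N]\bigr)=\frac{\prod_j(1-t^{e_j})}{\det(1-tx\,|\,V)}.
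\end{equation}

\begin{lem}\label{fixed}
Let $D$ be a finite multiset of positive integers. Suppose that $p_\lambda(t)\prod_{d\in D}(1-t^d)$ is a polynomial for every $\lambda$. Then for every $\ell\ge1$,
$$\dim Q^{\mu_\ell}\le\#\{d\in D:\ell\mid d\}.$$
\end{lem}

\begin{proof}
Let $I\subset R$ be generated by the homogeneous elements of degree not divisible by $\ell$. Then $R/I$ is the ring of functions on $Q^{\mu_\ell}$. By reductivity it is also the ring of invariants in $\C[V]/I\C[V]$.

The latter module has a finite equivariant graded resolution, whose terms are sums of shifts of modules $\C[V]\otimes W$ with $W$ a finite-dimensional representation. Taking invariants shows that the Hilbert series of $R/I$ is a finite $\Z[t]$-linear combination of the $p_\lambda$. So its pole at a primitive $\ell$th root of unity has order at most $\#\{d\in D:\ell\mid d\}$. On the other hand this series is a function of $t^\ell$. Its pole there has the same order as its pole at $t=1$, namely $\dim R/I$.
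\end{proof}

\subsection{Facts from invariant theory}\label{invfacts}
Since $\check G$ is connected and has no characters, every irreducible factor of an invariant is invariant. Hence the fraction field of $R$ is the field of invariant rational functions, and
\begin{equation}\label{dimQ}
\dim Q\ge\dim V-\dim\check G.
\end{equation}
We use two deeper results.
\begin{itemize}
\item[(K)] If $\dim Q=2$, then $R$ is a polynomial ring \cite{Kempf}.
\item[(KPV)] Let $\check G$ be simple and $V$ irreducible and nontrivial. Then $V$ is cofree if and only if the generic stabilizer in the image of $\check G$ in $\GL(V)$ is nontrivial \cite{KPV,Popov}. This holds when $\dim V\le\dim\check G$. Up to automorphisms, the cofree $V$ with $\dim Q\ge2$ are the adjoint representations of rank at least $2$ and the following.
\end{itemize}
$$\begin{array}{ll|ll}
(\check G,V)&\mbox{degrees}&(\check G,V)&\mbox{degrees}\\ \hline
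(\SO_m,S^2_0),\ m=3\mbox{ or }m\ge5&2,3,\dots,m&(\SL_9,\wedge^3)&12,18,24,30\\
(\Sp_{2m},\wedge^2_0),\ m\ge3&2,3,\dots,m&(\Sp_8,\wedge^4_0)&\mbox{those of }E_6\\
(F_4,\C^{26})&2,3&(\SL_8,\wedge^4)&\mbox{those of }E_7\\
(\SL_3,S^3)&4,6&(\mathrm{Spin}_{16},\C^{128})&\mbox{those of }E_8\\
(\mathrm{Spin}_{13},\C^{64})&8,12&&
\end{array}$$

\section{Integral representations}

\subsection{The definition}
Fix a rational number $\kappa>0$, and put
$$t=q^{-1/2-s/\kappa},\qquad u=q^{-1/2+s/\kappa}.$$
Thus $tu=q^{-1}$, and $u=\bar t$ for imaginary $s$.

\begin{defn}\label{represents}
The data of \S\ref{localperiod} \emph{represent $V$} if, at infinitely many places, there is a $G(\OO)$-invariant $\Psi\in\mathcal T$ with
\begin{equation}\label{unram}
\sum_\lambda\langle\Phi,T_\lambda\Psi\rangle_H\,\chi_\lambda(x)=\frac{\delta(s)}{\det(1-tx\,|\,V)}.
\end{equation}
This means that $\langle\Phi,T_\lambda\Psi\rangle_H=\delta(s)p_\lambda(t)$ for all $\lambda$ and all imaginary $s$.

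Suppose that $H\to G$ has finite kernel, so that $N=1$. Then
$$(\Phi_1,\Phi_2)=\int_{|z|=1}\langle\Phi_1,\Phi_2\rangle_H$$
is the $L^2$ product of the $H$-averages of $\Phi_1$ and $\Phi_2$. We say that the data represent $V$ \emph{isometrically} if $\Psi$ can also be chosen so that the vectors $z^jT_\lambda\Psi$ ($j\in\Z$) all have the same length and form an orthogonal basis of the $G(\OO)$-invariants in the resulting Hilbert space.
\end{defn}

The first part places no condition on $\Psi$. The next subsection shows that the usual unfolding produces such a $\Psi$, and that \eqref{unram} is then the usual unramified computation.

\subsection{Unfolding to the Whittaker model}
Take $\sigma$ trivial, and let $\Theta$ be an additive character of $H$. Put
$$Y=[P,P]\backslash J,\qquad A=P/[P,P]\simeq\Gm,\qquad\tilde G=G\times A.$$
Thus $Y$ is a cone over the flag variety with its vertex removed. Mellin transform identifies polynomial families in $I(s)$ with the $A(\OO)$-invariants in $C_c^\infty(Y(F))$. It takes $f^0$ to $1_{Y(\OO)}$, and multiplication by $z$ to unitary translation by a generator of $A(F)/A(\OO)$.

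Let $S\subset\tilde G$ be a subgroup with an additive character $\psi_S$. Let $U'$ be a unipotent subgroup normalized by $S$, such that $S\cap U'$ is normal in $U'$ with abelian quotient. Suppose that the additive characters of $U'$ extending $\psi_S|_{S\cap U'}$ form a nonempty affine space, on which $S$ has an open orbit $S\psi'$. A \emph{Fourier expansion} replaces $S$ by $S'=\mathrm{Stab}_S(\psi')U'$, with the character $\psi_{S'}$ given by $\psi_S$ and $\psi'$. An exchange of roots is the case in which the orbit is everything.

Say that the data \emph{unfold} if the following hold.
\begin{itemize}
\item $H\times A$ has an open orbit on $Y$, whose stabilizer $S$ embeds in $\tilde G$.
\item Finitely many Fourier expansions lead from $(S,\Theta|_S)$ to $U$ with a generic character $\psi_U$.
\item Each open orbit that occurs is a single orbit on $F$-points.
\end{itemize}
This is the procedure of \cite[\S9.5]{SV}. It covers the integrals for $\GL_m\times\GL_m$ and for the exterior square \cite{JS}, and the two integrals in \cite{CV}.

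\begin{prop}\label{unfold}
If the data unfold, there is a $\Psi$ for which the left side of \eqref{unram} is the unfolded local integral against the unramified Whittaker function with parameter $x$. If moreover $H\to G$ has finite kernel, then $\Psi$ has the basis property of Definition \ref{represents}.
\end{prop}

\begin{proof}
Consider one Fourier expansion. Fourier transform along $(S\cap U')\backslash U'$ identifies the compact induction of $\psi_S$ to $SU'$ with the Schwartz space of the affine space of characters. The functions supported on the open orbit form the compact induction of $\psi_{S'}$, and they are dense in $L^2$. Inducing to $\tilde G$ and composing the steps, we obtain an equivariant isometry
$$\iota:C_c^\infty(U\backslash\tilde G,\psi_U)\longrightarrow C_c^\infty(S\backslash\tilde G,\psi_S)$$
with dense image in $L^2$. Its adjoint is the sequence of unipotent integrations performed in the unfolding.

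Averaging over $H(F)$ maps the elements of $\mathcal T$ supported over the open orbit onto the $A(\OO)$-invariants of the target of $\iota$. Let $w_0$ be the Whittaker function supported on $U(F)\tilde G(\OO)$ with value $1$ on $\tilde G(\OO)$. Choose a $G(\OO)$-invariant $\Psi$, supported over the open orbit, with average $\iota(w_0)$.

The group $N$ acts freely on the open orbit, and its orbits are closed in $Y$ because $Y$ is quasi-affine and $N$ is unipotent. So each coefficient of $\langle\Phi,T_\lambda\Psi\rangle_H$, as a polynomial in $z$, is an ordinary compactly supported integral. It equals the pairing of the $H$-average of $\Phi$ with the corresponding $\iota(z^jT_\lambda w_0)$.

By the Casselman--Shalika formula \cite{CS}, the $z^jT_\lambda w_0$ form an orthonormal basis of the unramified vectors in $L^2(U\backslash\tilde G,\psi_U)$. The coefficients of the Whittaker function with parameter $x$ in this basis are the $\chi_\lambda(x)$, twisted by powers of $z$. This gives the first assertion. The second follows because $\iota$ is an isometry with dense image and the open orbit has full measure.
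\end{proof}

\section{Geometry of the dual nilradical}

\subsection{The degrees of an Eisenstein series}
In the variables $t,u$, formula \eqref{delta} reads
\begin{equation}\label{deltatu}
\delta(t,u)=\prod_{(i,m)}(1-t^au^b),\qquad a+b=m+1,\quad a-b=i\kappa.
\end{equation}
Replacing $s$ by $-s$ exchanges $t$ and $u$. The multiset of \emph{degrees} records the factors with $b=0$:
\begin{equation}\label{Ddef}
D=\{\,m+1:\ [m]\subset\uu_i,\ m+1=i\kappa\,\}.
\end{equation}
In the generic case every $m$ is $1$, so every degree is $2$.

\begin{lem}\label{kappa}
If the data represent $V$, then $n/\kappa$ is an integer.
\end{lem}

\begin{proof}
By Proposition \ref{laurent} and \eqref{unram}, each $p_\lambda(t)$ is invariant under $s\mapsto s+2\pi\sqrt{-1}\,n/\log q$. This shift multiplies $t$ by $\exp(-2\pi\sqrt{-1}\,n/\kappa)$. Since $V\ne0$, some $p_\lambda$ has a nonzero linear term.
\end{proof}

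\subsection{The degenerate case}

\begin{prop}\label{degrees}
Let $\xi$ be principal and $n/\kappa$ an integer. Then $D$ has at most one element or is one of the lists \eqref{lists}. In particular $|D|\le r$. We have $|D|\ge3$ only in the following four cases:
$$\begin{array}{c|cccc}
(\check J,\check M)&(F_4,A_2\tilde A_1)&(E_7,A_4A_2)&(E_8,A_4A_3)&(E_8,A_4A_2A_1)\\ \hline
D&(2,3,4)&(2,4,6)&(2,3,4,5)&(2,3,4,5,6)
\end{array}$$
\end{prop}

\begin{proof}
Suppose that $J$ is classical. In type $A$ we have $\uu=\uu_1=[k]\otimes[k']$. In the other types, $\check M$ is isogenous to the product of $\GL_k$ and a classical group. The standard representation $W$ of the latter restricts under $\xi$ to $0$, $[2l]$, $[2l+1]$, or $[2l-1]\oplus[1]$ with $l\ge2$. In every case $W$ is multiplicity free. The pieces of $\uu$ are $[k]\otimes W$ and one of $S^2[k]$, $\wedge^2[k]$.

If $r=1$, then $\uu$ is multiplicity free by the Clebsch--Gordan rule, so $|D|\le1$. If $r=2$, then $n\le2$, so $\kappa\le2$. The first piece can contribute only if $\kappa=2$, through a summand $[1]$. That summand has the multiplicity of $[k]$ in $W$, which is at most one. The second piece is multiplicity free and can contribute only the degree $2\kappa$. Hence $D$ is contained in $(2,4)$.

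For exceptional $J$, read $D$ from the table in Appendix \ref{table}. Finally, the degrees in each list are distinct, so they come from different pieces $\uu_i$. This gives $|D|\le r$.
\end{proof}

From \eqref{lists} we obtain, in the degenerate case,
\begin{equation}\label{counts}
\#\{d\in D:\ell\mid d\}\ \le\ 5,\ 3,\ 2,\ 1\quad\mbox{for }\ell=1,\ 2,\ 3,\ 4\mbox{ respectively}.
\end{equation}

\section{Invariants and the normalizing factor}

\begin{thm}\label{thmA}
Suppose that the data of \S\ref{localperiod} represent $V$. Then for every $\ell\ge1$,
\begin{equation}\label{mainineq}
\dim(V\git\check G)^{\mu_\ell}\le\#\{d\in D:\ell\mid d\}.
\end{equation}
If the Eisenstein series is degenerate, then the following also hold.
\begin{itemize}
\item[(i)] $\dim V\git\check G\le|D|\le\min(r,5)$.
\item[(ii)] Outside the four cases of Proposition \ref{degrees}, $V$ is cofree.
\item[(iii)] If $\check G$ is simple and $V$ is irreducible, then $V$ is cofree in those cases as well, except possibly when $V=S^6\C^2$ and $(\check J,\check M)=(E_8,A_4A_2A_1)$.
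\end{itemize}
\end{thm}

\begin{thm}\label{thmB}
Suppose that the data represent $V$ isometrically. Then every exponent $b$ in \eqref{deltatu} is nonnegative, and the Hilbert series of $\C[V\oplus V^*]^{\check G}$ is
\begin{equation}\label{mainid}
\mathcal H(t,u)=\frac{c(tu)}{\delta(t,u)\,\delta(u,t)}
\end{equation}
for some function $c$ of one variable. The Hilbert series of $\C[V]^{\check G}$ is $\prod_{d\in D}(1-t^d)^{-1}$.
\end{thm}

We prove these in \S\ref{proofA} and \S\ref{proofB}, and then draw the consequences.

\subsection{The inequality}\label{proofA}
By Proposition \ref{laurent} and \eqref{unram}, the function $\delta(s)p_\lambda(t)$ is entire in $s$. The poles of $p_\lambda$ lie on $|t|=1$, where $|u|=q^{-1}$. There the factors of \eqref{deltatu} with $b\ne0$ do not vanish. So $p_\lambda(t)\prod_{d\in D}(1-t^d)$ has no poles, and is a polynomial. Lemma \ref{fixed} now gives \eqref{mainineq}.

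Assume that the Eisenstein series is degenerate. Part (i) is the case $\ell=1$, combined with Lemma \ref{kappa} and Proposition \ref{degrees}.

In part (ii) we have $\dim Q\le2$. If $\dim Q\le1$, the normal graded domain $R$ is $\C$ or $\C[f]$, and $V$ is cofree. If $\dim Q=2$, then (K) gives $R=\C[f_1,f_2]$ with $f_1,f_2$ homogeneous. A common irreducible factor of $f_1$ and $f_2$ in $\C[V]$ would lie in $R$, so there is none. Thus $f_1,f_2$ is a regular sequence, and $V$ is cofree.

In part (iii), we have $\dim V\le\dim\check G+5$ by (i) and \eqref{dimQ}. By (KPV) we may assume $\dim V>\dim\check G$. Weyl's dimension formula leaves, up to automorphisms,
\begin{gather*}
(\SL_2,S^k)\mbox{ for }3\le k\le7,\quad(\SL_3,S^3),\quad(\SO_5,S^2_0),\quad(\SO_6,S^2_0),\quad(\SL_9,\wedge^3),\\
(\SL_4,S^3),\quad(\SL_4,S^{(2,1)}).
\end{gather*}
Binary cubics have $\dim Q=1$, and the representations listed in (KPV) are cofree. This leaves $S^5,S^6,S^7$ for $\SL_2$ and the last two representations of $\SL_4$.

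For $S^7\C^2$ and for the two representations of $\SL_4$, a central element acts by $-1$. So $Q^{\mu_2}=Q$ has dimension at least $5$, contradicting \eqref{mainineq} and \eqref{counts}.

The invariants of binary quintics are generated in degrees $4,8,12,18$, and $\dim Q=3$. So $Q^{\mu_4}$ is the zero locus of the last generator and has dimension $2$. This again contradicts \eqref{mainineq} and \eqref{counts}.

The invariants of binary sextics are generated in degrees $2,4,6,10,15$, and $\dim Q=4$. So $\dim Q^{\mu_2}=3$. The only list with at least four degrees, three of them even, is $(2,3,4,5,6)$. This is the stated exception, and Theorem \ref{thmA} is proved. \qed

\subsection{The identity}\label{proofB}
At almost all places the preimage of $G(\OO)$ in $H(F)$ is $H(\OO)$, because $H\to G$ is finite. The function $\langle1_{G(\OO)},h\,1_{G(\OO)}\rangle$ vanishes outside that subgroup, and the subgroup fixes $\Phi$. Therefore $\langle\Phi,\Phi\rangle_H=1$ for all imaginary $s$. Equivalently,
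$$(z^k\Phi,\Phi)=0\qquad(k\ne0).$$
Expand this inner product in the basis $z^jT_\lambda\Psi$. The coordinates of $\Phi$ are, up to a common factor, the Fourier coefficients of the functions $\delta(s)p_\lambda(t)$. Parseval's identity therefore gives
$$\int_{|z|=1}z^k\sum_\lambda|\delta(s)p_\lambda(t)|^2=0\qquad(k\ne0).$$
By \eqref{bigraded}, this says that
$$\mathcal F(t,u)=\mathcal H(t,u)\,\delta(t,u)\,\delta(u,t)$$
does not depend on $s$.

Now $\mathcal F$ is a nonzero rational function in suitable roots of $t$ and $u$, and it does not depend on the place. Its derivative $(t\partial_t-u\partial_u)\mathcal F$ vanishes on the curve $tu=q^{-1}$ for infinitely many $q$, hence identically. So $\mathcal F=c(tu)$, which is \eqref{mainid}.

Restrict to real $0<t,u<1$, where $\mathcal H$ is finite. Suppose that some factor has $b<0$. Since $a>0$, the function $\mathcal F$ vanishes on the curve $u=t^{-a/b}$ inside this square. Along that curve $tu$ takes every value in $(0,1)$, so $c=0$, a contradiction. Thus all $b\ge0$.

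Finally let $u\to0$. Then $\delta(u,t)\to1$ and $\delta(t,u)\to\prod_{d\in D}(1-t^d)$. So $p_0(t)\prod_{d\in D}(1-t^d)$ is constant, and its value at $t=0$ is $1$. This proves Theorem \ref{thmB}. \qed

\subsection{Comparison with the spectral period of the null cone}

\begin{cor}\label{nullcone}
Suppose that data with a degenerate Eisenstein series represent $V$ isometrically. Assume that $|D|\le2$, or that $\check G$ is simple and $V$ is irreducible. Then $V$ is cofree, and its basic invariants have exactly the degrees $D$. The local integral equals
$$\mathrm{tr}\bigl(tx\,|\,\C[\mathcal N]\bigr)\cdot\prod_{b>0}(1-t^au^b).$$
\end{cor}

\begin{proof}
Theorem \ref{thmB} gives $\dim Q=|D|$. This rules out the exception in Theorem \ref{thmA}(iii), where $\dim Q=4$ and $|D|=5$. So $V$ is cofree. Its degrees are determined by its Hilbert series, and the last formula follows from \eqref{nonlinear} and \eqref{unram}.
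\end{proof}

\begin{rem}
Theorem \ref{thmB} explains the ``towers'' of \cite{GR} in both directions. Isometric integrals with the same Eisenstein series and the same $\kappa$ represent $L$-functions whose invariants have the same Hilbert series. Conversely, $V$ determines the whole normalizing factor. Indeed, if $\delta_1$ and $\delta_2$ both satisfy \eqref{mainid}, then for fixed $q$ the function $|\delta_1/\delta_2|$ is constant on $|t|=q^{-1/2}$. Both are polynomials in a root of $t$, with constant term $1$ and no zeros in $|t|\le q^{-1/2}$. By the maximum principle they are equal.
\end{rem}

\subsection{$L$-functions with no integral representation}

\begin{cor}\label{nogo}
The following hold for integrals in the sense of Definition \ref{represents}.
\begin{itemize}
\item[(i)] Let $\check G$ be simple and $V$ irreducible, with $\dim V\git\check G\ge2$. If $V$ is represented using a degenerate Eisenstein series, then up to automorphisms it is one of:
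\begin{itemize}
\item the adjoint representation of $A_2,A_3,A_4,A_5,B_2,B_3,C_3$ or $G_2$;
\item $(\SO_m,S^2_0)$ with $m=3,5,6$, or $(\Sp_{2m},\wedge^2_0)$ with $3\le m\le6$;
\item $(F_4,\C^{26})$, $(\SL_3,S^3)$ or $(\SL_2,S^6)$.
\end{itemize}
\item[(ii)] No integral with a degenerate Eisenstein series represents $(\C^2)^{\otimes k}$ for $\SL_2^k$ with $k\ge4$, or $(\C^m)^{\otimes3}$ for $\SL_m^3$ with $m\ge3$.
\item[(iii)] For $m\ge3$, the triple product $(\C^m)^{\otimes3}$ is not represented using a generic Eisenstein series either, even if the inducing representation supplies one or two of the three factors.
\end{itemize}
\end{cor}

\begin{proof}
(i) Apart from $S^6\C^2$, the representation is cofree by Theorem \ref{thmA}. Since $|D|\ge2$, the list $D$ occurs in \eqref{lists}. By \eqref{mainineq}, each basic degree of $V$ divides an element of $D$, so it is at most $6$. At most three of the basic degrees are even. Now inspect (KPV).

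(ii) For $(\C^2)^{\otimes k}$ we have $Q=Q^{\mu_2}$, of dimension at least $2^k-3k\ge4$. For $(\C^3)^{\otimes3}$ we have $Q=Q^{\mu_3}$, of dimension at least $3$. For $m\ge4$ we have $\dim Q\ge m^3-3(m^2-1)>5$. Each case contradicts \eqref{mainineq} and \eqref{counts}.

(iii) Here $\check G$ acts through one, two or three of the factors $\SL_m$. In each case $Q=Q^{\mu_m}$, and $\dim Q>0$ by \eqref{dimQ}. But every element of $D$ equals $2$, so \eqref{mainineq} fails for $\ell=m$.
\end{proof}

Part (i) excludes $S^5\C^2$, the adjoint representation of $\SL_m$ for $m\ge7$, and the spin representation of $\mathrm{Spin}_{2m+1}$ for $m\ge6$.

\section{Examples}

\subsection{Ginzburg's example}
Here $H=G=\SL_3\subset J=G_2$ and $V=\mathfrak{sl}_3$. The pieces of $\uu$ are $[2],[1],[2]$, and $\kappa=1$. Thus
$$\delta=(1-t^2u)(1-t^2)(1-t^3),\qquad D=(2,3).$$
The invariants of two traceless $3\times3$ matrices were computed by Teranishi \cite{Teranishi}. Their Hilbert series is indeed \eqref{mainid}, with
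$$c(y)=\frac{1+y^3}{(1-y)(1-y^2)}.$$

\subsection{Garrett's example}
Here $J=\mathrm{PGSp}_6$, the parabolic is Siegel's, and $V=(\C^2)^{\otimes3}$. The pieces of $\uu$ are $[3],[3]$, and $\kappa=2$. Thus
$$\delta=(1-t^3u)(1-t^4),\qquad D=(4).$$
The invariant of degree $4$ is the hyperdeterminant. The Hilbert series for $V\oplus V^*$ computed in \cite{LTT} is \eqref{mainid}, with
$$c(y)=\frac{(1+y^2)(1+y^3)}{(1-y)(1-y^2)^2}.$$

In both examples exactly one factor of $\delta$ has $b>0$. That factor is cancelled when one sums over all integral points of the affine cone, rather than the primitive ones. By Corollary \ref{nullcone}, what remains is the nonlinear $L$-function of the null cone, as found in \cite{CV}.

\subsection{Adjoint $L$-functions of $\GL_4$ and $\GL_5$}
The integrals of Bump--Ginzburg \cite{BG} and Ginzburg--Hundley \cite{GH2} use Fourier coefficients of degenerate Eisenstein series on $F_4$ and $E_8$. The degrees of the invariants are $(2,3,4)$ and $(2,3,4,5)$, and both lists appear in Proposition \ref{degrees}. Theorem \ref{thmA} shows that, among degenerate Eisenstein series, the first $L$-function requires an exceptional group and the second requires $E_8$.

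\appendix
\section{The exceptional groups}\label{table}

The table lists the dimensions $m$ of the summands of $\uu_1\mid\uu_2\mid\cdots$ under the principal $\SL_2$ of $\check M$. A tilde marks short roots. The weights of this $\SL_2$ on $\uu_i$ are, up to a shift, twice the heights of the roots in $\uu_i$, so each row can be checked by counting roots. Alternatively one can use the Clebsch--Gordan rule. For example, for $A_4A_3\subset E_8$ the first piece is $\wedge^2[5]\otimes[4]=([7]\oplus[3])\otimes[4]$.

The last column gives $D$ for $\kappa=n$. For $\kappa=n/2,n/3,\dots$, the multiset $D$ is empty in every row.

{\small
$$\begin{array}{llcll}
\check J&\check M&n&\uu_1\mid\uu_2\mid\cdots&D\\ \hline
G_2&\tilde A_1&1&4\mid1&2\\
&A_1&1&2\mid1\mid2&2,3\\ \hline
F_4&B_3&1&7,1\mid7&\emptyset\\
&C_3&1&10,4\mid1&2\\
&\tilde A_2A_1&1&6,4,2\mid5,1\mid2&2,3\\
&A_2\tilde A_1&1&4,2\mid5,3,1\mid2\mid3&2,3,4\\ \hline
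E_6&D_5&3&11,5&\emptyset\\
&A_5&1&10,6,4\mid1&2\\
&A_4A_1&3&8,6,4,2\mid5&3,6\\
&A_2A_2A_1&1&6,4,4,2,2\mid5,3,1\mid2&2,3\\ \hline
E_7&E_6&2&17,9,1&2\\
&D_6&1&16,10,6\mid1&2\\
&A_6&2&13,9,7,5,1\mid7&2\\
&D_5A_1&1&12,10,6,4\mid9,1&2\\
&A_5A_1&1&10,8,6,4,2\mid9,5,1\mid2&2,3\\
&A_4A_2&2&9,7,5,5,3,1\mid7,5,3\mid5&2,4,6\\
&A_3A_2A_1&1&7,5,5,3,3,1\mid7,5,3,3\mid5,3\mid3&4\\ \hline
E_8&E_7&1&28,18,10\mid1&2\\
&D_7&1&22,16,12,10,4\mid13,1&2\\
&E_6A_1&1&18,16,10,8,2\mid17,9,1\mid2&2,3\\
&A_7&1&16,12,10,8,6,4\mid13,9,5,1\mid8&2\\
&D_5A_2&1&13,11,9,7,5,3\mid11,9,7,3\mid11,5\mid3&4\\
&A_6A_1&1&12,10,8,6,4,2\mid13,9,7,5,1\mid8,6\mid7&2\\
&A_4A_3&1&10,8,6,6,4,4,2\mid9,7,5,5,3,1\mid8,6,4,2\mid7,3\mid4&2,3,4,5\\
&A_4A_2A_1&1&8,6,6,4,4,2\mid9,7,5,5,3,1\mid8,6,4,2\mid7,5,3\mid4,2\mid5&2,3,4,5,6
\end{array}$$
}

\end{document}
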